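\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\ds}{d_\star}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Release}{\textsc{Release}}
\newcommand{\Wake}{\textsc{Wake}}
\newcommand{\Open}{\textsc{Open}}
\newcommand{\Push}{\textsc{Push}}
\newcommand{\Pop}{\textsc{Pop}}

\title{Fully Dynamic Connectivity Oracles Under Vertex Failures\\
via a Simple Contraction Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
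A \emph{vertex-failure connectivity oracle} receives a set $D$ of $d\le\ds$ failed vertices of a graph $G$ and then answers connectivity queries in $G-D$. For a fixed graph, oracles with essentially optimal bounds are known \cite{DP20,LS22,LW24,BFSW26}. If the graph also undergoes edge insertions and deletions, the known solutions for general $d$ spend $n^{\Omega(1)}$ time on some operation.

We give a deterministic fully dynamic oracle in which every operation takes $\poly(\ds,\log n)$ time. It inserts or deletes an edge in $\Ot(\ds^{10})$ amortized time, processes a failure set in $\Ot(d^{10})$ worst-case time regardless of the degrees of the failed vertices, and answers a query in $\Ot(d)$ worst-case time. Thus polylogarithmic dynamic connectivity survives any polylogarithmic number of vertex failures. Under standard conjectures, the query time is optimal up to subpolynomial factors, and combinatorial algorithms cannot avoid a polynomial dependence on $\ds$ in the edge update time. The only nontrivial black box that we use is a dynamic minimum spanning forest algorithm.
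\end{abstract}

\tableofcontents

\section{Introduction}

Contraction behaves well under vertex failures. If a graph is partitioned into connected clusters, then $d$ failed vertices damage at most $d$ clusters, and every other cluster can still be treated as a single vertex. This remains true when clusters are nested, since each failure damages only one cluster per level. However, a damaged cluster can be examined quickly only if it has few edges, and this property is hard to preserve in a changing graph.

\paragraph{Fully Dynamic Vertex-Failure Oracles.}
Let $G$ be an undirected graph on $n$ vertices, initially without edges, and let $\ds$ be a parameter. A \emph{fully dynamic $\ds$-vertex-failure connectivity oracle} supports the following operations in any order.
\begin{itemize}
\item \emph{Edge update:} insert an edge into $G$ or delete an edge from $G$.
\item \emph{Failure update:} replace the failure set by a given set $D\subseteq V$ of size $d\le\ds$.
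\item \emph{Query:} report whether two given vertices are connected in $G-D$.
\end{itemize}
Only the number of simultaneous failures is bounded. The number of edge updates is unlimited.

\paragraph{History.}
The problem generalizes two well-studied ones. Without failures, it is fully dynamic connectivity, which Holm, de Lichtenberg, and Thorup \cite{HDT01} solved deterministically in polylogarithmic amortized time. They did the same for biconnectivity, which concerns a single failed vertex.

Without edge updates, it is the problem introduced by Duan and Pettie \cite{DP10}; see also \cite{BS19,PSSTV22,Kos23,LLPSW26}. A sequence of works based on low-degree hierarchies \cite{DP20,LS22,LW24} led to the recent oracle of Bhattacharya, Farokhnejad, Saranurak, and Wang \cite{BFSW26}. It has $\Ot(m\ds)$ preprocessing time, $\Ot(d^2)$ failure update time, and $O(d)$ query time, and these bounds are conditionally optimal up to subpolynomial factors.

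Neither line of work handles the operation of the other. A dynamic connectivity structure pays for the whole degree of a failed vertex, and a static oracle has to be rebuilt as edge updates accumulate. The dynamic subgraph connectivity structure of Chan, P\u{a}tra\c{s}cu, and Roditty \cite{CPR11} supports both kinds of updates, but in polynomial time. (The ``fully dynamic sensitivity oracles'' of \cite{LW24} address a different problem, in which one batch of vertices of a fixed graph is switched on or off.) This leaves a basic question:
\begin{center}
\emph{Can edge updates, vertex failures, and connectivity queries\\ all be supported in $\poly(\ds,\log n)$ time?}
\end{center}

\subsection{Our Result}

We answer the question affirmatively.

\begin{theorem}[Fully Dynamic Vertex-Failure Oracle]\label{thm:main}
There is a deterministic fully dynamic $\ds$-vertex-failure connectivity oracle with
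\begin{enumerate}
\item $\Ot(\ds^{10})$ amortized time per edge update;
\item $\Ot(d^{10})$ worst-case time per failure update, where $d=\max\{1,|D|\}$; and
\item $\Ot(d)$ worst-case time per query.
\end{enumerate}
It is initialized in $\Ot(n)$ time and uses $\Ot(n+\ds^2m)$ space, where $m$ is the current number of edges.
\end{theorem}

To our knowledge, this is the first such oracle in which all operations take $\poly(\ds)\,n^{o(1)}$ time, even allowing randomization. Table~\ref{tab:oracle} compares it with the earlier approaches.

Under the online matrix-vector conjecture, query time $d^{1-o(1)}$ is necessary even for static graphs \cite{HKNS15}. For combinatorial algorithms, edge update time $\ds^{1-o(1)}$ is necessary under the Boolean matrix multiplication conjecture (Appendix~\ref{app:lower}). We do not claim that the exponent $10$ is optimal, and on a static graph the oracle of \cite{BFSW26} has a much better dependence on $d$.

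\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Edge update & Failure update & Query\\
\hline\hline
Delete all edges at $D$ in \cite{HDT01} & $\Ot(1)$ & $\Ot(\sum_{v\in D}\deg v)$ & $\Ot(1)$\\
\hline
Rebuild the oracle of \cite{BFSW26} & $\Ot(m\ds)$ & $\Ot(d^2)$ & $O(d)$\\
\hline
Subgraph connectivity \cite{CPR11} & $\Ot(m^{2/3})$ & $\Ot(dm^{2/3})$ & $\Ot(m^{1/3})$\\
\hline
This paper & $\Ot(\ds^{10})$ & $\Ot(d^{10})$ & $\Ot(d)$\\
\hline
\end{tabular}
\caption{Connectivity under edge updates and vertex failures. Update times may be amortized.\label{tab:oracle}}
\end{table}

\subsection{A Hierarchy in Which Changes Do Not Multiply}

We do not maintain a low-degree hierarchy. Instead, we repeatedly shrink the edge set by a constant factor. One level contracts small connected groups of vertices, passes a fault-tolerant certificate of the contracted graph to the next level, and stores the other edges. A group none of whose edges is passed on is \emph{asleep}. After a failure, we inspect only the edges at damaged groups and a few edges that lead out of sleeping groups.

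The difficulty is the dynamic maintenance. If each change at one level caused two changes at the next, the $\Theta(\log n)$ levels would give polynomial update time. There are two sources of such growth.
\begin{itemize}
\item Stored edges that become necessary again raise the degrees of other clusters. Those clusters must then be taken apart, which makes more edges necessary. We choose the certificate so that taking a cluster apart brings back a number of edges that is \emph{independent of its degree}. With a large enough degree threshold, the cascade dies out.
\item A sleeping group that receives an edge needs $\ds+1$ connections to the rest of the graph, and each of them may end in a sleeping group of a higher level. We let it \emph{lean} on a single such group and postpone the other connections. Few groups lean on any one vertex, so a failure update can afford to reconnect all that are affected.
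\end{itemize}

Several ingredients come from earlier work. Bounded-size clustering goes back to Frederickson \cite{Fre85}. The principle that one can either contract many low-degree vertices or discard many redundant ones underlies the static algorithms of Bodlaender \cite{Bod96} and Korhonen \cite{Kor25}. Our certificate uses fault-tolerant sampling \cite{CK09,DK11}, derandomized by hit-and-miss hashing \cite{KP21} and made stable by minimum spanning forests as in \cite{EGIN97}. Periodically rebuilding a stack of shrinking sparsifiers is standard; see, for example, \cite{CGHPS20,MP26}. Leaving an undamaged region through one of $d+1$ neighbors is the query idea of \cite{DP20}. Our contribution is to combine these ingredients so that the losses add over the levels.

\paragraph{Notation.}
The graph $G=(V,E)$ is simple, $n=|V|\ge2$, and $1\le\ds\le n$. An edge that is deleted and inserted again counts as a new edge. An edge \emph{touches} a vertex set if it has an endpoint in it. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$. Let $\Pi$ be the set of the first $\lceil3\ds\log_2n\rceil$ primes, and let $q$ be the largest of them. Then $|\Pi|\le q$ and $\ds+3\le q=\Ot(\ds)$. We set
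\[
h=\lceil2\log_2n\rceil,\qquad b=24q^4,\qquad \rho=30h^2q^4b,\qquad \Delta=4h^2\rho .
\]
Both $\rho$ and $\Delta$ are $\Ot(\ds^8)$.

\section{A Single Level}\label{sec:level}

The input to a level is a partition $\calP$ of $V$ into sets that induce connected subgraphs, called \emph{nodes}, and a nonempty edge set $I\subseteq E$. The level coarsens $\calP$ and selects at most a quarter of $I$ to pass on. The \emph{volume} of a vertex set is the sum of the degrees of its vertices in $(V,I)$.

\subsection{Algorithm Description}\label{sec:level-alg}

\paragraph{Step 1: Groups.}
Each node of positive volume starts as a \emph{group}. A group is \emph{light} if its volume is less than $b$, and \emph{heavy} otherwise. Scan $I$. Whenever an edge joins two distinct light groups, merge them and call the edge a \emph{tree edge}. Volumes only grow, so at the end:
\begin{itemize}
\item no edge of $I$ joins two distinct light groups;
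\item there are at most $2|I|/b$ heavy groups; and
\item a group formed by merging has volume less than $2b$, and so consists of fewer than $2b$ nodes.
\end{itemize}
Make each group a single node of $\calP$. Give the groups distinct \emph{colors} from $\{1,\dots,n\}$, and give each vertex of a group that color. Let $N$ be the set of non-tree edges of $I$.

\paragraph{Step 2: Forests.}
For each $p\in\Pi$ and each triple $\alpha,\beta,\gamma$ of residues modulo $p$, not necessarily distinct, define a \emph{sample}. It consists of the edges of $N$ whose endpoint colors, taken modulo $p$, form the unordered pair $\{\alpha,\beta\}$ or $\{\alpha,\gamma\}$. Fix a linear order on $N$. View each sample $\sigma$ as a multigraph on the node set $\calP$, and let $F_\sigma$ be its minimum spanning forest under this order.

Later, edges may be deleted from $N$ and nodes of $\calP$ may be split. The groups (as vertex sets), their colors, their classification as light or heavy, and the order never change. The forest $F_\sigma$ always refers to the current nodes and the remaining edges. A light group is \emph{intact} until it is split or an edge of $N$ touching it is deleted; from then on it is \emph{broken}. In particular, an intact light group is a node.

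An edge is \emph{essential} if it belongs to some forest $F_\sigma$ in which neither of its ends is both a leaf and an intact light group.

\paragraph{Step 3: Anchors.}
For each light group $x$, choose edges of $N$ from $x$ to $\ds+1$ distinct heavy groups, one edge for each. If $x$ is adjacent in $N$ to fewer heavy groups, choose one edge to each of them. These edges are the \emph{anchors} of $x$. The \emph{far end} of an anchor is its endpoint outside $x$.

\paragraph{Step 4: Output.}
A light group is \emph{awake} if an essential edge touches it, and \emph{asleep} otherwise. The level \emph{passes on} the essential edges and the anchors of the awake groups. It \emph{stores} all other edges of $I$, including the tree edges. No edge that is passed on touches a sleeping group.

\subsection{Correctness}

\begin{lemma}\label{lem:samples}
Every edge belongs to at most $4q^2$ samples, and every color occurs in at most $3q^3$ samples. Suppose that at most $\ds$ colors are called \emph{bad} and the others \emph{good}. If $e,e'\in N$, possibly equal, have only good colors and share a color, then some sample contains both of them and no edge with a bad color.
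\end{lemma}

\begin{proof}
For each prime $p$, an edge belongs to at most $4p$ samples and a color occurs in at most $3p^2$ samples. This gives the first two bounds.

The edges $e,e'$ have at most three colors. The product of the absolute differences between these colors and the bad colors is a positive integer smaller than $n^{3\ds}$. It has fewer than $3\ds\log_2n$ prime divisors, so some $p\in\Pi$ does not divide it. Let $\alpha$ be the residue of the shared color, and let $\beta$ and $\gamma$ be the residues of the other colors of $e$ and $e'$. No bad color has any of these residues.
\end{proof}

\begin{lemma}[Shrinking]\label{lem:shrink}
Step 4 passes on at most $|I|/4$ edges.
\end{lemma}

\begin{proof}
Suppose that $f$ heavy groups occur in a sample $\sigma$. Remove from $F_\sigma$ the isolated nodes and the light leaves. Light groups are not adjacent to each other, so every remaining light group still has degree at least two. Root each remaining tree at a heavy group. Every light group then has a heavy child. Hence at most $f$ light groups and at most $2f$ edges remain.

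The sample therefore accounts for at most $2f$ essential edges and $(\ds+1)f$ anchors, which is at most $qf$ edges in total. By Lemma~\ref{lem:samples}, the sum over all samples is at most $q\cdot3q^3\cdot2|I|/b=|I|/4$.
\end{proof}

The next two lemmas hold after any sequence of splits and deletions.

\begin{lemma}[Certificate]\label{lem:cert}
Let at most $\ds$ colors be bad. Let $y,y'$ be nodes with good colors, neither of which is an intact light group. Suppose that $y$ and $y'$ are adjacent in $N$, or that both are adjacent in $N$ to the same node with a good color. Then $y$ and $y'$ are connected by a path of essential edges all of whose nodes have good colors.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:samples}, $y$ and $y'$ are connected in a sample $\sigma$ without bad colors. Take the path between them in $F_\sigma$. Its internal nodes are not leaves, and its ends are not intact light groups. So all of its edges are essential.
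\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Deleting an edge, or splitting a node into fewer than $2b$ nodes, creates at most $13q^3b$ new essential edges.
\end{lemma}

\begin{proof}
An edge of $\sigma$ belongs to $F_\sigma$ exactly when its ends are not connected by earlier edges of $\sigma$. Both operations preserve this property, so no edge leaves a forest unless it is deleted. The size of $F_\sigma$ is the number of nodes minus the number of components. Consequently, a split adds fewer than $2b$ edges to each of the at most $3q^3$ forests whose sample contains the color of the node. A deletion adds at most one edge to each of at most $4q^2$ forests. In both cases there are at most $6q^3b$ additions.

An edge that was already in a forest can become essential in two ways. First, its light leaf may receive another edge of that forest. This happens to at most one edge per addition, since an added edge has at most one intact light end. Second, its light end may break. The operation breaks at most one group, and fewer than $b$ edges touch that group. The total is at most $12q^3b+b$.
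\end{proof}

The bound in Lemma~\ref{lem:stable} does not depend on the degree of the node that is split. This is the reason why the parts of a split node keep its color.

\section{The Dynamic Hierarchy}\label{sec:hierarchy}

We keep a stack of levels $1,\dots,\ell$ and a set of edges called the \emph{buffer}. Every edge of $G$ is stored either at exactly one level or in the buffer. Let $E_{>i}$ be the set of edges stored above level $i$ or in the buffer, so that $E_{>0}=E$. We write $I_i$ and $N_i$ for the sets $I$ and $N$ of level $i$, and $s_i$ for the size of $I_i$ when the level was built.

We also keep a laminar family of \emph{clusters}. Every single vertex is a cluster of level $0$. Every group formed by merging at level $i$ becomes a cluster of level $i$, and its \emph{children} are the merged nodes. Its tree edges stay stored at level $i$ for as long as it remains a cluster, so every cluster induces a connected subgraph of $G$. A maximal cluster is a \emph{root}. The current node set $\calP_i$ of level $i$ consists of the maximal clusters among those of level at most $i$.

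An intact light group is asleep, awake, or \emph{leaning}. A leaning group has a distinguished anchor, its \emph{support}, and a distinguished higher level, its \emph{deadline}. A broken group has none of the three states.

\begin{definition}[Valid Hierarchy]\label{def:valid}
The hierarchy is \emph{valid} if the following properties hold for every level $i$.
\begin{enumerate}
\item[(1)] Every essential edge of level $i$ is in $E_{>i}$.
\item[(2)] The set $E_{>i}$ contains all anchors of every awake group of level $i$ and the support of every leaning group of level $i$. It contains no edge that touches a sleeping group of level $i$.
\item[(3)] Every sleeping group of level $i$ is a root and is disjoint from all groups of higher levels.
\item[(4)] Every group of level $i$ with at least two vertices is touched by at most $2b+\Delta$ edges of $I_i$.
\item[(5)] There are at most $h$ levels, and every vertex is the far end of the supports of at most $h$ leaning groups.
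\end{enumerate}
\end{definition}

The far end of an anchor lies in a heavy group of the anchor's level. Property (3) therefore has the following consequence.

\begin{observation}\label{obs:up}
Sleeping groups are pairwise disjoint. If the far end of an anchor of level $i$ lies in a sleeping group, then that group has level greater than $i$.
\end{observation}

This section proves the following theorem.

\begin{theorem}\label{thm:hierarchy}
A valid hierarchy whose buffer is empty after every edge update can be maintained deterministically in $\Ot(\ds^{10})$ amortized time per edge update and $\Ot(n+\ds^2m)$ space.
\end{theorem}

\subsection{Construction}

Every level has an \emph{age}, and every cluster with at least two vertices has a \emph{load}. Both counters start at zero. Level $i$ is \emph{stale} if its age exceeds $s_i/4$. A cluster is \emph{overloaded} if its load is at least $\Delta$.

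We use five procedures. The phrase ``level $i$ releases $e$'' means that we call $\Release(e)$ if $e$ is stored at level $i$, and do nothing otherwise.

\paragraph{$\Release(e)$.}
Move $e$ to the buffer and increment the age of every level. For each endpoint $v$ of $e$, increment the load of every non-singleton cluster containing $v$, and if $v$ lies in a sleeping group $x$, call $\Wake(x)$.

\paragraph{$\Wake(x)$.}
Let $i$ be the level of the sleeping group $x$.
\begin{itemize}
\item If no anchor of $x$ has its far end in a sleeping group, make $x$ awake. Level $i$ releases all anchors of $x$.
\item Otherwise, choose an anchor $e$ whose far end lies in a sleeping group $y$ of the \emph{lowest} possible level $j$. Make $x$ leaning, with support $e$ and deadline $j$. Call $\Wake(y)$. Then level $i$ releases $e$.
\end{itemize}

\paragraph{$\Open(C)$.}
Let $C$ be a cluster of level $j\ge1$. If $C$ has a parent, open the parent first. Now $C$ is a root; remove it from the family of clusters. At every level $i\ge j$, this splits the node $C$ into its children. Update the forests of these levels, and mark $C$ broken wherever it is a light group. Then level $j$ releases the tree edges of $C$, and every level releases its new essential edges.

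\paragraph{$\Push$.}
Build level $\ell+1$ as in Section~\ref{sec:level-alg}, with the roots as nodes and the buffer as $I$. The edges that are passed on stay in the buffer.

\paragraph{$\Pop(j)$.}
Discard levels $j,\dots,\ell$ and their clusters, and move the edges stored at these levels to the buffer. These moves are not releases. Then make every remaining leaning group with deadline at least $j$ awake, and let its level release its anchors.

\paragraph{Handling an Edge Update.}
To insert an edge $e$, call $\Release(e)$.

To delete an edge $e$, first open the cluster of which $e$ is a tree edge, if there is one. Then remove $e$ from $G$ and from every $N_i$ containing it. At each such level, update the forests and mark the light group touched by $e$, if any, as broken. Increment every age, and let every level release its new essential edges.

In both cases, finish by repeatedly applying the first applicable rule below, until none applies.
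\begin{enumerate}
\item If a cluster $C$ is overloaded, call $\Open(C)$.
\item If a level $j$ is stale, call $\Pop(j)$.
\item If the buffer is nonempty, call $\Push$.
\end{enumerate}

\subsection{Analysis}

\begin{lemma}\label{lem:valid}
The hierarchy is valid whenever the three rules are tested. Moreover, $s_{i+1}\le s_i/2$ for all $i<\ell$.
\end{lemma}

\begin{proof}
We use induction over the execution. While level $i$ exists, an edge enters $E_{>i}$ only through $\Release$ and leaves it only by being deleted.

\medskip\noindent\textbf{Properties (1) and (2).}
They hold when a level is built. Afterwards, every new essential edge is released. The required anchors are released at every change of state, and deleting an anchor breaks its group. Finally, $\Release$ wakes every sleeping group touched by the released edge.

\medskip\noindent\textbf{Property (3).}
A sleeping group is a root when its level is built, and no group falls asleep later. At a subsequent $\Push$, no buffer edge touches it, by Property (2). It has volume zero and joins no group of the new level. If it is opened, it breaks. So Property (3) and Observation~\ref{obs:up} hold during the procedures as well.

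\medskip\noindent\textbf{Property (4).}
A group formed by merging has volume less than $2b$. Any other group with at least two vertices is a cluster $C$ of some level $j<i$, and $C$ was not overloaded when level $i$ was built. Every edge then in the buffer either belonged to $I_j$ or had been released after $C$ was created. Fewer than $2b$ edges of the first kind and fewer than $\Delta$ of the second kind touch $C$.

\medskip\noindent\textbf{Property (5).}
When level $i+1$ is built, level $i$ is not stale. The buffer consists of at most $s_i/4$ edges passed on by level $i$ (Lemma~\ref{lem:shrink}) and at most $s_i/4$ edges released since. Hence $s_{i+1}\le s_i/2$. Since $s_1\le n^2/2$ and $s_\ell\ge1$, we get $\ell\le h$.

Suppose that a group leans with deadline $j$ and that its support has far end $v$. When it started leaning, it woke the group of level $j$ containing $v$. Level $j$ has not been discarded since, as that would have ended the leaning. A group is woken only once, so for each $v$ and $j$ there is at most one such leaning group.
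\end{proof}

Call a release \emph{secondary} if $\Wake$ or $\Pop$ makes it directly, and \emph{primary} otherwise. The next lemma is the purpose of leaning.

\begin{lemma}\label{lem:wake}
A secondary release never finds an endpoint in a sleeping group. Consequently, the total number of releases is at most $2hq$ times the number of primary releases.
\end{lemma}

\begin{proof}
Consider $\Wake(x)$. Sleeping groups are disjoint, so once $x$ changes state, no vertex of $x$ lies in a sleeping group. In the first case of the procedure, no far end lies in one either. In the second case, the only sleeping group containing the far end of $e$ is woken before $e$ is released.

Now suppose that $\Pop(j)$ releases the anchors of a group $x$ with deadline $j'\ge j$. Just after $x$ started leaning, no endpoint of an anchor of $x$ lay in a sleeping group of level less than $j'$, by the choice of $j'$. The levels that survive $\Pop(j)$ lie below $j'$. They have existed ever since, and they have gained no sleeping groups. This proves the first statement.

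A primary release thus starts at most two chains of calls to $\Wake$, and these chains do not branch. By Observation~\ref{obs:up}, each chain contains at most $h$ groups. Every secondary release is the release of an anchor of a woken group by that group's level, which happens at most $\ds+1$ times per group. Finally, $1+2h(\ds+1)\le2hq$.
\end{proof}

\begin{lemma}\label{lem:count}
During the first $U$ edge updates, there are at most $2\rho(h+1)U$ releases. The inputs of all calls to $\Push$ have total size $O(\rho h^2U)$.
\end{lemma}

\begin{proof}
Consider any finite prefix of the execution of these updates. Let $Z$ be the number of releases in it and $K$ the number of opened clusters.

A cluster has fewer than $2b$ children. By Lemma~\ref{lem:stable}, opening one cluster makes at most $2b+13q^3bh\le15q^3bh$ primary releases. The same bound holds for an insertion, and for a deletion apart from the clusters that it opens. Lemma~\ref{lem:wake} gives
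\[
Z\le2hq\cdot15q^3bh\cdot(U+K)=\rho\,(U+K).
\]
A release adds at most $2h$ to the total load. Rule 1 removes a cluster of load at least $\Delta$, so it is applied at most $2hZ/\Delta$ times. Each application, and each deletion, opens at most $h$ clusters. Hence
\[
K\le hU+\frac{2h^2Z}{\Delta}=hU+\frac{Z}{2\rho}.
\]
Together, the two inequalities give $Z\le2\rho(h+1)U$.

A $\Push$ with input size $s$ removes at least $3s/4$ edges from the buffer. Edges enter the buffer only through releases and through $\Pop$. If a stale level $j$ has age $a$, then $\Pop(j)$ moves at most $s_j+a<5a$ edges from the discarded levels. The ages of all levels together are incremented at most $h(Z+U)$ times. So the total input size is at most $\frac43\bigl(Z+5h(Z+U)\bigr)$.

These bounds also limit the number of applications of each rule, so every update terminates.
\end{proof}

\subsection{Implementation Details}\label{sec:impl}

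We use the following result.

\begin{theorem}[\cite{HDT01}]\label{thm:hdt}
There is a deterministic algorithm that maintains a minimum spanning forest of an initially empty graph on $\nu$ vertices under edge insertions and deletions, and reports the changes to the forest. It takes $O(\log^4\nu)$ amortized time per update and near-linear space.
\end{theorem}

\paragraph{Clusters and Groups.}
Clusters have parent and child pointers. Each level records the group of each of its nodes that has one, and the children of an opened cluster inherit these records. A vertex lies in at most $h+1$ clusters. So in $\Ot(1)$ time we can find its root, its node and group at any level, and the sleeping group containing it. Each group of level $i$ lists the edges of $I_i$ that touch it. Each leaning group is listed at its deadline and at the far end of its support.

\paragraph{Forests.}
For every nonempty sample we run one instance of Theorem~\ref{thm:hdt}, omitting loops and subdividing edges to avoid parallel ones. To split a node, we delete its edges from their instances and insert them again with their new ends. After the split or deletion is complete, we read off the new essential edges from the net changes to the forests and from the edge list of the newly broken group, as in the proof of Lemma~\ref{lem:stable}.

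\paragraph{Running Time and Space.}
The node containing a given vertex is split at most $h$ times during the life of level $i$. Every edge is in at most $4q^2$ samples. Hence all forest operations of the level take $\Ot(q^2s_i)$ time in total. This bound also covers building and discarding the level, and scanning the edges of each group when it is woken or breaks.

The remaining work is $\Ot(1)$ per release and per edge update, since the work on the children of an opened cluster can be charged to its released tree edges. By Lemma~\ref{lem:count}, the total time is $\Ot(q^2\rho U)=\Ot(\ds^{10}U)$.

Level $i$ takes $\Ot(q^2s_i)$ space, and $\sum_is_i\le2s_1$. Ages count deletions and level $1$ is not stale after an update, so $m\ge3s_1/4$. This completes the proof of Theorem~\ref{thm:hierarchy}.

\section{The Connectivity Oracle}\label{sec:oracle}

Fix a valid hierarchy with an empty buffer and a set $D$ of at most $d\le\ds$ failed vertices, where $d\ge1$. The procedures in this section only read the hierarchy.

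\subsection{Pieces and Exits}

A \emph{piece} is a maximal cluster among those disjoint from $D$. The pieces partition $V\setminus D$, and each of them is connected in $G-D$. For $Y\subseteq E$, let $G\langle Y\rangle$ be the multigraph on the pieces formed by the edges of $Y$ that do not touch $D$.

A group, and its color, is \emph{bad} if the group meets $D$, and \emph{good} otherwise. Each level has at most $d$ bad groups. A node with a good color is a cluster disjoint from $D$, so it lies inside one piece. We mark the bad groups and the clusters meeting $D$ in $\Ot(d)$ time. After that, the piece of a vertex can be found in $\Ot(1)$ time.

The \emph{exit} of a good intact light group $x$ is its first anchor that leads to a good group of the same level, if there is such an anchor. Anchors lead to distinct groups, so we find the exit, or learn that there is none, by inspecting at most $d+1$ anchors. By Step 3, \emph{$x$ has an exit whenever a non-tree edge of its level joins it to another good group}.

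A good sleeping group with an exit is called \emph{transient}. To \emph{climb} from a vertex $v$, we repeat the following step: while $v$ lies in a transient group, replace $v$ by the far end of that group's exit. By Observation~\ref{obs:up}, a climb has at most $h$ steps, so it takes $\Ot(d)$ time. If it starts outside $D$, it stays in one component of $G-D$.

\subsection{Processing a Failure Set}

We compute a set $R\subseteq E$ of \emph{revealed} edges in three steps.
\begin{enumerate}
\item[(R1)] For every level $i$ and every bad group of level $i$ with at least two vertices, reveal all edges of $I_i\cap E$ that touch the group.
\item[(R2)] For every good leaning group whose support leads to a bad group of the same level, reveal the exit, if there is one.
\item[(R3)] Climb from both endpoints of every edge revealed in (R1) or (R2), and reveal all exits used.
\end{enumerate}
After (R3), \emph{if an edge of $R$ touches a transient group, then the exit of that group is in $R$}. We then compute the connected components of $G\langle R\rangle$, leaving isolated pieces implicit.

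\paragraph{Running Time.}
By Property (4), step (R1) scans at most $dh(2b+\Delta)$ edges. For a group handled in (R2), consider the bad group to which its support leads. If that group has at least two vertices, the support was scanned in (R1) at the same level. Otherwise, it is a single vertex $v\in D$, and the leaning group is one of the at most $h$ groups listed at $v$, by Property (5). So all groups in (R2) are found among $O(dh\Delta)$ candidates. Each exit and each climb takes $\Ot(d)$ time. The total is $\Ot(d^2\Delta)=\Ot(d^2\ds^8)$.

\subsection{Answering Queries}

If $s\in D$ or $t\in D$, report that $s$ and $t$ are disconnected. Otherwise, climb from $s$ and from $t$, and report whether the pieces of the two resulting vertices lie in the same component of $G\langle R\rangle$. This takes $\Ot(d)$ time.

\paragraph{Correctness.}
A climb preserves the component of $G-D$ and ends outside all transient groups. It remains to prove the following lemma.

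\begin{lemma}\label{lem:query}
Let $s,t\in V\setminus D$ lie in no transient group. Then $s$ and $t$ are connected in $G-D$ if and only if their pieces are connected in $G\langle R\rangle$.
\end{lemma}

\begin{proof}
The ``if'' direction holds because pieces are connected in $G-D$. For the converse, let $Y_i=R\cup E_{>i}$. Then $Y_0=E$, and $Y_\ell=R$ because the buffer is empty. It suffices to show, for each level $i$, that if the pieces of $s$ and $t$ are joined by a simple path $P$ in $G\langle Y_{i-1}\rangle$, then they are connected in $G\langle Y_i\rangle$. Write $u\sim v$ if the pieces of $u$ and $v$ are connected in $G\langle Y_i\rangle$. All groups and nodes below belong to level $i$.

Let $uv$ be an edge of $P$ that is not in $Y_i$. It is stored at level $i$, is not revealed, and does not touch $D$. Both $u$ and $v$ lie in good groups: a bad group with one vertex is contained in $D$, and the edges at larger bad groups are revealed in (R1). The vertices $u$ and $v$ lie in different pieces, and hence in different nodes. So $uv$ is not a tree edge, and $uv\in N_i$.

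By Property (1), every path given by Lemma~\ref{lem:cert} uses only edges of $Y_i$. Each of its nodes lies inside a piece, so the path connects its ends in $G\langle Y_i\rangle$. In particular, if neither $u$ nor $v$ lies in an intact light group, then $u\sim v$.

Otherwise, say that $u$ lies in an intact light group $x$. Then $v$ lies in a good heavy group, and $x$ has an exit. Let $W_x$ be the set of vertices in good heavy groups that are joined to $x$ by an edge of $N_i$. It contains $v$, and Lemma~\ref{lem:cert} gives
\begin{equation}\label{eq:W}
w\sim w'\qquad\text{for all }w,w'\in W_x .
\end{equation}
The group $x$ lies inside one piece. So $u\sim v$ as soon as $Y_i$ contains an anchor of $x$ with its far end in $W_x$. This happens in each of the following cases.
\begin{itemize}
\item \emph{$x$ is awake.} Its exit is in $E_{>i}$, by Property (2).
\item \emph{$x$ is leaning.} Its support is in $E_{>i}$. Either the support has its far end in $W_x$, or the exit is revealed in (R2).
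\item \emph{$x$ is asleep and an edge of $R$ touches it.} Then $x$ is transient, and its exit is in $R$ by (R3).
\end{itemize}

In the only remaining case, $x$ is transient and no edge of $R$ touches it. By Property (3), $x$ is a root, so it is itself a piece. It contains neither $s$ nor $t$, so it is an internal vertex of $P$. Let $u'v'$, with $u'\in x$, be the other edge of $P$ at $x$. By Property (2), no edge of $E_{>i}$ touches $x$, so $u'v'\notin Y_i$. The argument above then applies to $u'v'$ and shows that $v'\in W_x$. By \eqref{eq:W}, $v\sim v'$.

Thus every edge of $P$ outside $Y_i$ can be bypassed in $G\langle Y_i\rangle$, either alone or together with the other edge of $P$ at the same sleeping group. These pairs of edges are disjoint, because an edge of $I_i$ touches at most one light group. Hence $s\sim t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Maintain one hierarchy of Theorem~\ref{thm:hierarchy} with parameter $\ds$, and one for each power of two smaller than $\ds$. Together they take $\Ot(\ds^{10})$ amortized time per edge update and $\Ot(n+\ds^2m)$ space.

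Given a failure set, use the hierarchy with the smallest parameter that is at least $d$. This parameter is at most $2d$, so the failure set is processed in $\Ot(d^{10})$ time. Queries take $\Ot(d)$ time and are correct by Lemma~\ref{lem:query}. After every edge update we process the current failure set again, which stays within the edge update bound.
\end{proof}

\appendix
\section{The Edge Update Time Must Depend on \texorpdfstring{$\ds$}{d*}}\label{app:lower}

Long and Saranurak \cite{LS22} proved a conditional lower bound on the preprocessing time of static oracles. For completeness, we give a version of that bound for edge updates. The Boolean matrix multiplication conjecture states that, for every constant $\varepsilon>0$, no combinatorial algorithm multiplies two $M\times M$ Boolean matrices in $O(M^{3-\varepsilon})$ time.

\begin{proposition}
Let $0<\delta<1$ and $c\ge1$ be constants. Under this conjecture, no combinatorial fully dynamic oracle has initialization time $n^{1+o(1)}$, amortized edge update time $\ds^{1-\delta}n^{o(1)}$, and failure update and query times $\ds^{\,c}\,n^{o(1)}$.
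\end{proposition}

\begin{proof}
Let $r=\lfloor M^{1/(c+2)}\rfloor$ and $\ds=2r$. An $M\times M$ product consists of $O((M/r)^2)$ products of an $r\times M$ matrix $A$ with an $M\times r$ matrix $B$. For each of them, create vertices $x_1,\dots,x_r$, $y_1,\dots,y_M$, and $z_1,\dots,z_r$. Insert the edge $x_iy_k$ if $A_{ik}=1$, and the edge $y_kz_j$ if $B_{kj}=1$.

Let all $x$- and $z$-vertices other than $x_i$ and $z_j$ fail. Then $x_i$ and $z_j$ are connected exactly when $(AB)_{ij}=1$. We therefore obtain $AB$ in $(Mr^{2-\delta}+r^{c+2})M^{o(1)}$ time. The total time is $M^{3+o(1)}/r^{\delta}$, which contradicts the conjecture.
\end{proof}

\end{document}
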